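\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\RR{{\mathrm R}}
\def\Rc{{\mathrm{Rc}}}
\def\Rm{{\mathrm{Rm}}}
\def\R{{\mathbb R}}
\def\so{{\mathfrak{so}}}
\def\hh{{\mathfrak h}}
\def\NN{{\mathcal N}}
\def\MM{{\mathcal M}}
\def\LL{{\mathcal L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title[Pinching estimate and cylindrical singularities]{A Hamilton--Ivey Estimate And Cylindrical Singularities Of The Ricci Flow In All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hamilton--Ivey type pinching estimate for singularities modeled on $S^k\times\R^{n-k}$, for all $3\le k\le n$. If the curvature operator is bounded below by a small negative multiple of the scalar curvature, then its negative part is of lower order. We then show that every closed Ricci flow which starts everywhere close to such a cylinder satisfies this estimate up to its singular time. Consequently all its dilation limits have nonnegative curvature operator, and all its nonflat tangent flows are round spheres or cylinders. For $k\le n/2$, no invariant convex curvature cone can give this result.
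\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $(M^n,g(t))$, $t\in[0,T)$, be a maximal solution of Hamilton's Ricci flow \cite{H82}
\[
\frac{\partial}{\partial t}g=-2\Rc
\]
on a closed manifold, with $T<\infty$. In dimension three, the study of singularities rests on the estimate of R. Hamilton \cite{H95} and T. Ivey \cite{Iv}. It says that negative curvature is negligible wherever the curvature is large, so that every dilation limit is nonnegatively curved.

Much less is true in higher dimensions. D. Knopf \cite{Kn} and X. Cao \cite{Cao} bounded the traceless Ricci tensor by the scalar curvature and the Weyl tensor, and Cao showed that a singularity with bounded scalar curvature has a Ricci-flat model. According to the preprints \cite{OA1,OA2}, such singularities exist in high dimensions, though not in dimension four. One therefore looks for open classes of flows whose singularity models are as simple as in dimension three.

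The principal known class is that of positive isotropic curvature. Pinching estimates for it were proved by Hamilton \cite{H97}, S. Brendle \cite{Br18,Br19}, Z. Chen \cite{Ch}, J. H. Cho \cite{Cho}, and in all dimensions by Brendle and R. Tsiamis \cite{BT}. This condition admits the necks $S^{n-1}\times\R$, but no cylinder with two or more flat directions. For the latter, T. Colding and W. Minicozzi \cite{CM} proved rigidity, and H. Fang and Y. Li proved uniqueness of tangent flows (see \cite{FL}). These results do not describe the other singularities which can form from a perturbed cylinder, or the Type II models. For mean curvature flow, the corresponding information is supplied by the convexity estimate of G. Huisken and C. Sinestrari \cite{HS} and B. White \cite{Wh}.

\begin{definition}
Give $S^k$ the radius $\sqrt{2(k-1)}$. A closed manifold $(M^n,g)$ is \emph{$(k,\epsilon)$-cylindrical} if for every $x\in M$ there is an embedding of $S^k\times B(0,1/\epsilon)\subset S^k\times\R^{n-k}$ which maps a point of $S^k\times\{0\}$ to $x$, and pulls $g$ back to a metric $\epsilon$-close in $C^{[1/\epsilon]}$ to the product metric.
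\end{definition}

For example, the unit sphere bundle of any vector bundle of rank $k+1$ over any closed manifold has an open set of such metrics. In particular, arbitrary finitely presented fundamental groups occur.

In this paper, we prove the estimate
\begin{equation}\label{HI}
\Rm\ \ge\ -\,C\,\frac{1+|\RR|}{\big(\log(2+|\RR|)\big)^{1/7}}\qquad\text{on }M\times[0,T),
\end{equation}
with $C$ depending on the solution, in each of the following situations. Here $\epsilon=\epsilon(n)>0$.
\begin{enumerate}
\item The nonflat tangent flows at time $T$ are of the form $S^k\times\R^{n-k}$ with $k\ge3$, and $\Rm\ge-\epsilon\RR-A$ for some constant $A$ (Theorem \ref{main}).
\item The initial metric is $(k,\epsilon)$-cylindrical for some $k\ge 3$ (Theorem \ref{stable}). Nothing is assumed about later times.
\end{enumerate}
To our knowledge both statements are new as soon as there are two flat directions, starting with $S^3\times\R^2$. The case $k=2$ is not covered.

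The known pinching estimates are obtained from convex sets preserved by Hamilton's ODE. Our proof uses the partial differential equation itself. We show that, where the curvature is large, the curvature operator essentially dominates $\Rc\wedge\Rc/\RR$, even in directions where both are very small. This allows us to use the transformation of C. B\"ohm and B. Wilking \cite{BW} with the opposite sign.

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.

The paper is organized as follows. In Section 2, we introduce a modified curvature tensor and compute its evolution. In Section 3, we describe the regions of large curvature in an almost nonnegatively curved flow. In Section 4, we prove the pinching estimate. In Section 5, we apply it to singularity models and to the stability of cylinders.

\section{\textbf{Curvature Tensors and Their Evolution}}

We identify $\Lambda^2\R^n$ with $\so(n)$, and curvature tensors with symmetric operators on $\Lambda^2\R^n$, so that the unit sphere has curvature $I$. We write $A(\omega)=\langle A\omega,\omega\rangle$. Inequalities between tensors are inequalities of quadratic forms. For symmetric $2$-tensors, $h\wedge k$ is half the Kulkarni--Nomizu product, so $g\wedge g=I$. We put $(\mathring Ah)_{ik}=A_{ijkl}h_{jl}$. For a subspace $P\subset\R^n$ with orthonormal basis $\{w_i\}$, define the partial Ricci tensor
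\[
A[P](v,v)=\sum_iA(v\wedge w_i).
\]

If $A=\sum a_i\,\alpha_i\otimes\alpha_i$ and $B=\sum b_j\,\beta_j\otimes\beta_j$, then $\Rc(A)(v,v)=\sum a_i|\alpha_iv|^2$, and Hamilton's product \cite{H86} is
\begin{equation}\label{sharp}
A\#B=\tfrac12\sum a_ib_j\,[\alpha_i,\beta_j]\otimes[\alpha_i,\beta_j],\qquad
(A\#B)(\omega)=\tfrac12\sum a_i\,B([\alpha_i,\omega]).
\end{equation}
Both $\wedge$ and $\#$ are monotone on nonnegative tensors. Let $A^\#=A\#A$ and $Q(A)=A^2+A^\#$, and let $Q(\cdot,\cdot)$ be the associated symmetric bilinear map. We use Uhlenbeck's trick throughout, and put $\Box=\frac12(\partial_t-\Delta)$. Then $\Box\Rm=Q(\Rm)$. For an algebraic curvature tensor $A$ we have (see \cite{BW,Br18})
\begin{gather*}
\Rc(Q(A))=\mathring A\,\Rc(A),\qquad \scal(Q(A))=|\Rc(A)|^2,\\
2Q(A,h\wedge g)=(\mathring Ah)\wedge g+\Rc(A)\wedge h,\\
4Q(h\wedge g)=(n-2)h\wedge h+2(\tr h)\,h\wedge g-2h^2\wedge g+|h|^2I .
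\end{gather*}

For a small number $b>0$, define
\[
S=S_b=\Rm+2b\,\Rc\wedge g+(1+\tfrac1n)b^2\,\RR\,I,\qquad H=\Rc(S),\qquad s=\scal(S).
\]
The condition $S_b\ge0$ is weaker than $\Rm\ge0$. It implies that $\Rm\ge-Cb|\Rm|$, and hence that $|\Rm|$, $\RR$ and $s$ are comparable.

\begin{lemma}\label{evol}
Under the Ricci flow, write $\Box S=Q(S)+D$. If $b$ is small, then wherever $S\ge0$ we have
\[
-3b\,H\wedge H+cb^2s^2I\ \le\ D\ \le\ Cb^2s^2I .
\]
\end{lemma}

\begin{proof}
By the identities above, up to an error $O(b^3s^2)$,
\[
D=-2b\,\Rc\wedge\Rc+b^2\Big[\tfrac1n|\Rc|^2I-(4+\tfrac2n)\RR\,\Rc\wedge g-(n-2)\Rc\wedge\Rc+2\Rc^2\wedge g\Big].
\]
Substituting $\Rc=(1-(n-2)b)H-bsg+O(b^2s)$ gives
\[
D=-\big(2b-3(n-2)b^2\big)H\wedge H+b^2\Big[2\big(H-\tfrac{s}{2n}g\big)^2+\Big(\tfrac{|H|^2}{n}-\tfrac{s^2}{2n^2}\Big)g\Big]\wedge g+O(b^3s^2).
\]
The lemma follows, since $H\ge0$ and $|H|^2\ge s^2/n$.
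\end{proof}

\section{\textbf{Regions of Large Curvature}}

Let $\NN_{x,t}(\tau)$ be the Nash entropy of the conjugate heat kernel based at $(x,t)$. It is nonincreasing in $\tau$, and is bounded below by Perelman's $\mu(g(t-\tau),\tau)$. Let $\rho(x,t)$ be the supremum of all $r$ such that $|\Rm|\le r^{-2}$ on $B_{g(t)}(x,r)$ at all times in $[t-r^2,t+r^2]$ at which the flow is defined. We use the following results of R. Bamler; see \cite[Section 10]{Ba1}, \cite{Ba2} and \cite[Sections 2 and 15]{Ba3}.

\begin{enumerate}
\item[(B1)] A sequence of pointed closed flows on $[-T_i,0]$, $T_i\to\infty$, with Nash entropies bounded below, has a subsequence which $\mathbb F$-converges to a metric flow. The Nash entropies converge. The singular set has codimension at least four. The regular part is a Ricci flow spacetime, on which the metrics and the conjugate heat kernels converge smoothly. It consists of the limits of points at which $\rho$ stays bounded below, and it contains the limits of the corresponding parabolic balls. Its time slices are connected, and their completions are the time slices of the limit.
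\item[(B2)] The tangent flows of such a limit, at a point or at infinity, are again such limits. So are the tangent flows of a closed solution at its singular time. They are \emph{metric solitons}: the Nash entropy is a constant $\log\Theta$, and on the regular part at time $-1$,
\[
\Rc+\nabla^2f=\tfrac12g,\qquad \RR+|\nabla f|^2=f-\log\Theta,\qquad\RR\ge0 .
\]
If $\RR\equiv0$, the soliton is a Ricci-flat cone. We call $\Theta$ its \emph{density}.
\item[(B3)] If $\NN_{x,t}(r^2)\ge-c$, then $\rho(x,t)\ge cr$.
\end{enumerate}

\begin{definition}
A closed solution defined on $[0,t_0]$ or $[0,t_0)$ is \emph{$b$-pinched} if
\begin{enumerate}
\item[(a)] $|\Rm|\le1$ at $t=0$, and $\NN_{x,t}(\tau)\ge\log0.79$ for all $(x,t)$ and $\tau\le t$;
\item[(b)] $S_b\ge0$ wherever $|\Rm|>1$.
\end{enumerate}
\end{definition}

The goal of this section is the following theorem.

\begin{theorem}\label{holonomy}
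Let $(x_i,t_i)$ be points in $b_i$-pinched solutions, with $b_i\to0$ and $|\Rm|(x_i,t_i)\to\infty$. Then every limit of the tensors $(\Rm/\RR)(x_i,t_i)$ is nonnegative and has range $\Lambda^2U$, for a subspace $U\subset\R^n$ with $\dim U\ge3$.
\end{theorem}

We first explain the number $0.79$. Densities of many examples are computed in \cite{CHI}.

\begin{lemma}\label{density}
A complete nonflat gradient shrinking soliton with $\Rm\ge0$ has $\Theta\ge0.79$ if and only if it is $S^k\times\R^{n-k}$ with $k\ge3$. In that case $\Theta>0.79$.
\end{lemma}

\begin{proof}
By \cite{MW} (see also \cite{LN}), the soliton is a finite quotient $(N\times\R^j)/G$, where $N$ is a simply connected compact symmetric space. The density is multiplicative under products, and is divided by $|G|$ in the quotient. An $m$-dimensional Einstein factor with $\Rc=g/2$ contributes $\mathrm{Vol}/(4\pi e)^{m/2}$. Stirling's formula gives
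\[
\sqrt{2/e}\;e^{-1/(6m-6)}<\Theta(S^m)<\sqrt{2/e}<0.858 .
\]
Also $\Theta(S^2)=2/e<0.74$ and $\Theta(S^3)=2\sqrt\pi e^{-3/2}>0.7909$. Thus $\Theta(S^m)>0.79$ exactly when $m\ge3$. By Bishop's inequality, $\Theta<2/e$ if $N$ is reducible or $G$ is nontrivial. We have $\Theta(\mathbb{CP}^2)=9/(2e^2)<0.61$.

It remains to treat an irreducible $N^m$ other than $S^m$ and $\mathbb{CP}^2$. Scale it so that $\Rc=(m-1)g$. Let $\kappa_1,\dots,\kappa_{m-1}\ge0$ be the eigenvalues of the Jacobi operator of a unit vector $v$ on $v^\perp$. Their mean is $1$. We claim that $V=\sum(\kappa_i-1)^2\ge2$.

If the rank is at least two, one eigenvalue is $0$. Three others, coming from roots $\alpha,\beta,\alpha+\beta$, have the form $x^2,y^2,(x+y)^2$. If their sum is $p$, they contribute $p^2/2-2p+3\ge1$ to $V$. If the rank is one, then
\[
V=\frac{9d(m-1-d)(m-1)}{(m-1+3d)^2},\qquad d\in\{1,3,7\},
\]
and this exceeds $2$ for $\mathbb{CP}^j$ with $j\ge3$, for $\mathbb{HP}^j$ with $j\ge2$, and for $\mathbb{OP}^2$. The claim follows.

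The series $\log(\sin x/x)=-x^2/6-x^4/180-x^6/2835-\cdots$ has negative coefficients, and $\sum_i(\kappa_i^j-1)\ge(j-1)V$. So before the cut locus, the volume element in polar coordinates satisfies
\[
\prod_i\frac{\sin(\sqrt{\kappa_i}\,r)}{\sqrt{\kappa_i}}\le F(r)\sin^{m-1}r,\qquad F(r)=\exp\Big(-\frac{r^4}{90}-\frac{4r^6}{2835}\Big).
\]
The function $F$ is concave on $[0,2]$, with $F(\pi/2)<0.916$, and $F<0.77$ on $[2,\pi]$. Hence $F(r)+F(\pi-r)\le2\cdot0.916$ on $[0,\pi]$. It follows that $\Theta(N)\le0.916\,\Theta(S^m)<0.79$.
\end{proof}

\begin{lemma}\label{radius}
If $b$ is small, every $b$-pinched solution satisfies $\rho^{-2}\le C(1+|\Rm|)$.
\end{lemma}

\begin{proof}
Otherwise there are points with $\rho\to0$ and $\rho^2|\Rm|\to0$. Their times are bounded away from zero, by (a). Rescale so that $\rho=1$ and pass to a limit by (B1).

The rescaled flows satisfy $\RR\ge-o(1)$ and $|\Rm|\le C|\RR|+o(1)$. Since $\Box\RR\ge0$, the integral of $\RR$ against the conjugate heat kernel is at most the value of $\RR$ at the base point, which tends to zero. So the regular part of the limit is flat, and a tangent flow at infinity is a cone with flat regular part.

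If this cone were singular, iterated tangent flows would produce $\R^{n-m}\times\R^m/G$ with $m\ge4$ and $G$ nontrivial. Its density $1/|G|$ contradicts (a). So the cone is $\R^n$, and the Nash entropy of the limit vanishes identically. By (B3), $\rho\to\infty$ in the rescaled flows, a contradiction.
\end{proof}

By Shi's estimates, all derivatives of the curvature are therefore bounded at the curvature scale, in a backward parabolic ball about any point where $|\Rm|$ is large.

\begin{lemma}\label{soliton}
Let a metric soliton be a limit of $b_i$-pinched solutions, $b_i\to0$, rescaled by factors tending to infinity. Then it is $\R^n$, or $S^k\times\R^{n-k}$ with $k\ge3$.
\end{lemma}

\begin{proof}
On the regular part, $\Rm\ge0$ and $\rho^{-2}\le C\RR$. By (B2), $\sqrt{f-\log\Theta}$ is Lipschitz, so $\RR$ is bounded on bounded sets. Thus $\rho$ is bounded below on bounded sets, and the regular part is complete. Now apply Lemma \ref{density}.
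\end{proof}

\begin{proof}[Proof of Theorem \ref{holonomy}]
Rescale so that $\RR(x_i,t_i)=1$, shift $t_i$ to $0$, and pass to a limit. By Lemma \ref{radius}, a backward parabolic ball about the base point converges smoothly. Let $\MM$ be the union of its limit with the regular part, and let $o\in\MM$ be the base point. On $\MM$ we have $\Rm\ge0$ and $\rho^{-2}\le C\RR$. We do not know that $\MM$ is complete, so we argue along curves.

\smallskip
\emph{Step 1: curves.} By a curve we mean a map $\gamma:[0,\tau]\to\MM$ with $\gamma(0)=o$ and $\gamma(\sigma)$ at time $-\sigma$, for which Perelman's length
\[
\LL(\gamma)=\int_0^\tau\sqrt\sigma\,(\RR+|X|^2)\,d\sigma
\]
is finite. Here $X$ is the spatial velocity. Let $\Phi_\sigma$ be parallel transport along $\gamma$, with Uhlenbeck's connection in the time direction.

For fixed $\tau$, the curves with $\LL\le A$ lie in a compact subset of $\MM$. Indeed, they stay near $o$ for a definite time. After that,
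\[
\Big|\frac{d}{d\sigma}\log(1+\RR)\Big|\le C(\RR+|X|^2)
\]
bounds $\RR$ along them, so they are covered by chains of boundedly many parabolic balls of definite size.

By (B3) and Lemma \ref{soliton}, every tangent flow at infinity is $S^k\times\R^{n-k}$ with $k\ge3$. Hence there are points $z_j\in\MM$ at times $-\sigma_j=-2^j$ with the following properties. The flows $(\sigma_j^{-1}\MM,z_j)$ subconverge smoothly to such shrinking cylinders, and balls of radius $C\sqrt{\sigma_j}$ about the worldline of $z_j$ carry more than half of the conjugate heat kernel at times $-\sigma_j$ and $-\sigma_{j+1}$. So $z_{j+1}$ is within $C\sqrt{\sigma_j}$ of this worldline. Since the time slices are connected, we can join $o$ to one $z_j$ and then join consecutive ones. We obtain a curve $\gamma_0$ through all $z_j$ with $j$ large, such that
\begin{equation}\label{length}
\LL(\gamma_0|_{[0,\sigma_j]})\le C\sqrt{\sigma_j}\qquad\text{for large }j.
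\end{equation}

\smallskip
\emph{Step 2: holonomy.} We use Hamilton's strong maximum principle \cite[Section 8]{H86}, which is local. On a simply connected parabolic neighborhood, the range of $\Rm$ is the holonomy algebra. It is parallel in space, and piecewise constant and nondecreasing in time. Let $\hh$ be the range of $\Rm$ at $o$. Along every curve, the range of $\Rm$ is then contained in $\Phi_\sigma\hh$. Applying this to $\gamma_0$ and passing to a subsequence of the $j$, we find that $\hh\supset\so(P)$. Here $P$ is the limit of the sphere directions at $z_j$, transported back to $o$, and $\dim P\ge3$.

Let $U\supset P$ be maximal with $\so(U)\subset\hh$. Decomposing under $\so(U)$, we get
\[
\hh=\so(U)\oplus(U\wedge F)\oplus\hh',\qquad F\subset U^\perp,\quad \hh'\subset\so(U^\perp).
\]
Then $\so(U\oplus F)\subset\hh$, so $F=0$. It remains to prove that $\hh'=0$.

The splitting $U\oplus U^\perp$ is preserved by $\hh$. So near any curve, the flow is a product of two Ricci flows, with tangent spaces $\Phi_\sigma U$ and $\Phi_\sigma U^\perp$. Accordingly we write $\RR=\RR_1+\RR_2$, $X=X_1+X_2$ and $\LL=\LL_1+\LL_2$. Let $m=\dim U^\perp$, and suppose that the second factor is not flat at $o$.

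\smallskip
\emph{Step 3: the reduced volume of the second factor.} Fix $\delta>0$, take $j$ large and put $\tau=\sigma_j/\delta$. Let $\gamma_1$ follow $\gamma_0$ up to $z_j$, and then the worldline of $z_j$ up to $\sigma=\tau$.

The splitting extends over the simply connected, almost cylindrical region about this worldline. As $j\to\infty$, the second distribution converges to a parallel $m$-plane field in $\R^{n-k}$. So its leaf through the worldline contains a ball $B$ of radius $\sqrt\tau/\delta$ which is as close as we like to a static Euclidean ball for $\sigma\in[\sigma_j,\tau]$.

For $y\in B$ at time $-\tau$, consider the curves from $o$ to $y$ such that
\begin{itemize}
\item the functions $\Phi_\sigma^{-1}X_1$ and $\RR_1$ of $\sigma$ are the same as for $\gamma_1$;
\item $\Phi_\tau U^\perp=T_yB$.
\end{itemize}
This class is closed under weak limits, and $\LL_1$ is constant on it. It contains the curve which follows $\gamma_0$ to $z_j$ and then moves to $y$ within the leaf, linearly in $\sqrt\sigma$. By Step 1 it contains a minimizer of $\LL_2$. By \eqref{length}, the minimum $\ell_2(y)$ of $\LL_2/(2\sqrt\tau)$ satisfies
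\[
\ell_2(y)\le\frac{|y|^2}{4\tau(1-\sqrt\delta)}+C\sqrt\delta .
\]
Therefore, as first $j\to\infty$ and then $\delta\to0$,
\begin{equation}\label{redvol}
\int_B(4\pi\tau)^{-m/2}e^{-\ell_2}\ \ge\ 1-o(1).
\end{equation}

The class is preserved by small variations of the second component with fixed endpoints. So the second component of a minimizer is a locally minimizing $\LL$-geodesic of the second factor. Since $\Phi_\sigma^{-1}X_1$ is prescribed, the minimizer solves an ODE on the frame bundle, and is determined by $v=\lim_{\sigma\to0}\sqrt\sigma X_2\in U^\perp$.

Let $J(v,\sigma)$ be the Jacobian of the $\LL$-exponential map of the second factor. Perelman's computation \cite[Section 7.1]{P} uses only the second variation along the geodesic. It shows that
\[
w(v,\sigma)=(4\pi\sigma)^{-m/2}e^{-\LL_2/(2\sqrt\sigma)}J(v,\sigma)
\]
is nonincreasing in $\sigma$, with $w(v,0)=\pi^{-m/2}e^{-|v|^2}$. By the area formula, the integral in \eqref{redvol} is at most the integral of $w(v,\tau)$ over the initial vectors of minimizers.

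Choose $\sigma_*>0$, independent of $j$ and $\delta$, so small that the geodesics with $|v|\le1$ are minimizing and stay in a product neighborhood of $o$ for $\sigma\le\sigma_*$. Put
\[
\eta=\int_{|v|\le1}\big(w(v,0)-w(v,\sigma_*)\big)\,dv .
\]
If $\eta=0$, the equality case of Perelman's computation says that the second factor is a shrinking soliton with singular time $0$ along these geodesics. Its curvature is bounded, so it would be flat at $o$. Thus $\eta>0$. The integral in \eqref{redvol} is at most $1-\eta$, which is a contradiction.
\end{proof}

\section{\textbf{The Pinching Estimate}}

Our main theorem says that, at a cylindrical singularity, a small amount of negative curvature improves to none.

\begin{theorem}\label{main}
For every $n\ge3$ there is $\epsilon>0$ with the following property. Let $(M^n,g(t))$, $t\in[0,T)$, $T<\infty$, be a closed maximal solution, all of whose tangent flows at time $T$ have density greater than $0.79$. If $\Rm\ge-\epsilon\RR-A$ on $M\times[0,T)$ for some constant $A$, then \eqref{HI} holds.
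\end{theorem}

\begin{remark}
By Lemma \ref{density}, the density hypothesis holds if all nonflat tangent flows are $S^k\times\R^{n-k}$ with $k\ge3$. It also follows from the condition $\mu(g(0),T)>\log0.79$.
\end{remark}

\begin{remark}
Bamler, E. Cabezas-Rivas and Wilking \cite{BCW} showed that a lower bound on $\Rm$ deteriorates by a bounded factor during a short time, for noncollapsed initial data. Theorem \ref{main} concerns the singular time, and there the relative bound improves. We have not tried to optimize the exponent $1/7$.
\end{remark}

By Lemma \ref{evol}, the only obstacle to the positivity of $S$ is the term $-3b\,H\wedge H$. We will show that $H\wedge H\le Cb^{4/3}s^2$ in the null directions of $S$. Theorem \ref{holonomy} gives only $o(s^2)$, so we need estimates which see very small eigenvalues.

In Lemmas \ref{harnack}--\ref{strict} we consider a $b$-pinched solution. Where $|\Rm|>1$, we put
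\[
Y=S+b\,s^{-1}H\wedge H+b^2s\,I .
\]
The first lemma is a quantitative form of Hamilton's theorem that the range of a nonnegative curvature operator is a Lie algebra.

\begin{lemma}\label{harnack}
Let $0<\alpha<1$. If $b\le b(n,\alpha)$, then $Y^\#\le b^{-\alpha}sY$ wherever $|\Rm|\ge1/b$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\alpha$. Rescale so that $s=1$ at the given point, and let its time be $0$. Use normal coordinates and a radially parallel frame at time $0$, and extend the frame in time by Uhlenbeck's trick. Write $\nabla=\partial+\Gamma$, with $\Gamma$ valued in $\so(n)$. Let
\[
\Omega_r=\{|x|\le r,\ -r^2\le t\le0\},\qquad r_0=b^{\alpha/3}.
\]
By Lemma \ref{radius}, $S\ge0$ on $\Omega_{r_0}$, and all derivatives of $\Rm$ and $\Gamma$ are bounded there.

If all derivatives of a function $\phi$ are bounded and $r\le r_0$, then
\begin{equation}\label{poly}
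\sup_{\Omega_r}\big(|\phi|+r|\partial\phi|+r^2|\partial^2\phi|+r^2|\partial_t\phi|\big)\le \frac{C}{|\Omega'|}\int_{\Omega'}|\phi|+Cb^{10}
\end{equation}
for any box $\Omega'\subset\Omega_r$ of comparable size. To see this, replace $\phi$ by its Taylor polynomial of degree $[30/\alpha]+1$, and use the equivalence of norms on polynomials.

Let $\bar H$ be the average of $H+b^2g$ over $\Omega_{r_0}$. Put
\[
Z=b\,\bar H\wedge\bar H+b^2I,\qquad \tilde Y=S+Z .
\]
By \eqref{poly}, $H\le\Rc(\tilde Y)\le C\bar H$ on $\Omega_{r_0}$. Hence $-CZ\le D\le CZ$, by Lemma \ref{evol}. Write $\tilde Y=\sum a_i\,\alpha_i\otimes\alpha_i$ with $a_i\geq 0$. Then
\[
\sum a_i\bar H(\alpha_iv,\alpha_iv)\le C\Rc(\tilde Y)(v,v)\le C\bar H(v,v).
\]
So the maps $\sqrt{a_i}\,\alpha_i$ are bounded with respect to $\bar H$, and \eqref{sharp} gives
\begin{equation}\label{ZY}
\tilde Y\#Z\le CZ .
\end{equation}

Let $Y_r$ be the average of $\tilde Y$ over $\Omega_r$, so that $b^2I\le Y_r\le CI$. By \eqref{poly}, $\tilde Y\le CY_r$ on $\Omega_r$, and $Y_r$ is comparable to $Y_{r/2}$. Let $K(r)$ be the least constant with $Y_r^\#\le K(r)Y_r$. Then $K(r)\le Cb^{-2}$ and $K(r)\le CK(r/2)$. We claim that
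\begin{equation}\label{boot}
K(r)\le r^{-3}\quad\Longrightarrow\quad K(r)\le Cr^{-2}\ \text{ and }\ \tilde Y(0,0)\ge cY_r .
\end{equation}

Assume that $K(r)\le r^{-3}$. For $\beta\in\so(n)$, let $\|\beta\|$ be the operator norm of $\ad\beta$ with respect to the inner product $Y_r$. Always $\|\beta\|\le C|\beta|/b$. If $\beta\otimes\beta\le CY_r$, then $\|\beta\|\le Cr^{-3/2}$ by \eqref{sharp}. This applies to $\beta=Se$ for a unit $2$-form $e$. Since $\Rm-S=O(b)$, we obtain on $\Omega_r$
\[
\|\Rm\,e\|\le Cr^{-3/2},\qquad \|\partial\,\Rm\,e\|\le Cr^{-5/2},
\]
where the second bound follows from \eqref{poly}.

At time $0$, $\Gamma$ is a radial integral of the curvature, so $\|\Gamma\|\le Cr^{-1/2}$. Up to sign, $\partial_t\Gamma$ is the divergence of $\Rm$, so
\[
\|\partial_t\Gamma\|\le Cr^{-5/2}+Cr^{-3/2}\|\Gamma\| .
\]
Hence $\|\Gamma\|\le Cr^{-1/2}$ on all of $\Omega_r$, and $\|\partial\Gamma\|\le Cr^{-3/2}$ by \eqref{poly}.

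Now fix a constant $2$-form $\omega$ with $Y_r(\omega)=1$, and let $\phi=\tilde Y(\omega)$. Measured with $Y_r$, we have $S=O(1)$ and $\partial S=O(r^{-1})$. Expanding the connection Laplacian gives the scalar equation
\begin{equation}\label{scalar}
\Box\phi=Q(S)(\omega)+O(r^{-3/2}),\qquad Q(S)(\omega)\ge S^\#(\omega)\ge0 .
\end{equation}
So $\phi$ differs from a nonnegative supersolution of the heat equation by $O(r^{1/2})$. Its average over $\Omega_r$ is $1$. By \eqref{poly}, its average over $\{|x|\le r/4,\ -r^2/2\le t\le-r^2/4\}$ is at least $c$. The weak Harnack inequality gives $\phi(0,0)\ge c$. Thus $\tilde Y(0,0)\ge cY_r$.

Moreover, \eqref{poly} and \eqref{scalar} give $S^\#\le Cr^{-2}Y_r$. By \eqref{ZY}, at the origin
\[
cY_r^\#\le\tilde Y^\#\le S^\#+2\,\tilde Y\#Z\le Cr^{-2}Y_r .
\]
This proves \eqref{boot}.

The hypothesis of \eqref{boot} holds for $r\le b$. Doubling $r$ repeatedly, we see that it holds for $r=r_0$. Taking Ricci tensors in $\tilde Y(0,0)\ge cY_{r_0}$, we get $\bar H\le C(H+b^2g)$ at the origin. So $Y$, $\tilde Y$ and $Y_{r_0}$ are comparable there, and $Y^\#\le Cb^{-2\alpha/3}Y$.
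\end{proof}

We next combine this with Theorem \ref{holonomy}. Write $\tr_LH$ for the trace of $H$ over a subspace $L$.

\begin{lemma}\label{algebra}
Let $0<\alpha,\eta<1/10$ and $b\le b(n,\alpha,\eta)$. Then the following hold wherever $|\Rm|\ge1/b$.
\begin{enumerate}
\item If $\tr_LH=\eta s$, there is a hyperplane $L'\subset L$ with $Y[L'^\perp]\le b^{-\alpha}\,Y[L^\perp]$.
\item There is a subspace $L$ with $\tr_LH\le\eta s$ and $Y[L^\perp]\wedge Y[L^\perp]\le b^{-\alpha}sY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $b\to0$, scaled so that $s=1$. By Theorem \ref{holonomy}, we may assume that $Y\to A$, where $A\ge0$ has range $\Lambda^2U$ and $\dim U\ge3$. Write $p\lesssim q$ if, for every $\alpha'>0$, we eventually have $p\le b^{-\alpha'}q$. By Lemma \ref{harnack}, $Y^\#\lesssim Y$.

\smallskip
\emph{Step 1: an exact copy of $\so(3)$.} Let $|\beta|_*^2=\langle Y^{-1}\beta,\beta\rangle$. This is the least constant with $\beta\otimes\beta\le|\beta|_*^2Y$. By \eqref{sharp},
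\begin{equation}\label{bracket}
|[\beta,\beta']|_*\lesssim|\beta|_*\,|\beta'|_* .
\end{equation}
Call a sequence of real or complex $2$-forms \emph{controlled} if $|\beta|_*\lesssim1$. Each element $A\omega$ of $\Lambda^2U$ is the limit of a controlled sequence, namely $Y\omega$. We claim that every $3$-plane $E_0\subset U$ is a limit of $3$-planes $E$ whose unit $2$-forms are controlled.

Let $e_1,e_2,e_3$ be an orthonormal basis of $E_0$, and let $\beta\to e_1\wedge e_2$ be real and controlled. Then $\beta$ has two eigenvalues close to $\pm i$, with eigenvectors $u=(e_1'+ie_2')/\sqrt2$ and $\bar u$, where $e_1',e_2'$ are orthonormal and $e_j'\to e_j$. Its other eigenvalues tend to $0$. Let $F$ be the complexified orthogonal complement of $e_1',e_2'$.

The space $u\wedge F$ is the spectral subspace of $\ad\beta$ for an isolated cluster of eigenvalues. By Cauchy's formula and the Cayley--Hamilton theorem, the projection onto it is a polynomial in $\ad\beta$ of bounded degree with bounded coefficients. By \eqref{bracket}, it preserves controlled sequences. So there is a controlled $z=u\wedge x$ with $x\in F$ and $x\to e_3$. A direct computation gives
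\[
[[z,\bar z],z]=u\wedge\big((x\cdot x)\,\bar x-2|x|^2x\big),
\]
where the complex bilinear product $x\cdot x$ tends to $1$. Hence $u\wedge\bar x$ is controlled, and so is $u\wedge e_3'$, where $e_3'=\operatorname{Re}x/|\operatorname{Re}x|$. Its real and imaginary parts, and their bracket, prove the claim with $E=\operatorname{span}(e_1',e_2',e_3')$.

\smallskip
\emph{Step 2: averaging.} An element of $SO(E)$ acts on $2$-forms as a polynomial with bounded coefficients in $\ad\beta$, for a unit $\beta\in\Lambda^2E$. By \eqref{bracket}, the average $\bar Y$ of $Y$ over $SO(E)$ satisfies $Y\lesssim\bar Y\lesssim Y$.

By invariance, $\bar Y$ is block diagonal with respect to $\Lambda^2E\oplus(E\wedge E^\perp)\oplus\Lambda^2E^\perp$. The only other invariant component is totally skew in three vectors of $E$, and it vanishes by the Bianchi identity. If $\pi$ is the projection onto $E$, it follows that
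\[
\bar Y\ge a\,\pi\wedge\pi+2\,\pi\wedge h,\qquad \bar Y[E]=2a\pi+3h,
\]
where $h\ge0$ is supported on $E^\perp$, and $a>0$ is bounded above and below. Also $3h\wedge h\le(2\pi\wedge h)^\#\le\bar Y^\#\lesssim Y$. Therefore
\begin{equation}\label{EE}
Y[E]\wedge Y[E]\lesssim Y .
\end{equation}

Call a convergent sequence of subspaces $P$ \emph{thick} if the projection of its limit to $U$ has dimension at least two. For a symmetric $h\ge0$, the Cauchy--Schwarz inequality gives
\[
(h\wedge h)[P]\ge\big(\tr_Ph-\lambda_{\max}(h|_P)\big)\,h .
\]
The limit $A[E_0]$ of $Y[E]$ is positive definite on $U$. So \eqref{EE} implies
\begin{equation}\label{thick}
Y[E]\lesssim Y[P]\qquad\text{for every thick }P .
\end{equation}

\smallskip
\emph{Step 3: conclusion.} For (1), we may assume that $L$ converges. The eigenvalues of $\Rc(A)$ are at most $1/2$, and $\tr_{L^\perp}H=1-\eta$. So $L^\perp$ is thick. Since $\eta>0$, some unit vector $e\in U$ is not orthogonal to the limit of $L$. Choose $E_0\ni e$ and $e'\in E$ with $e'\to e$, and let $y$ be the normalized projection of $e'$ to $L$. Then
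\[
Y[\R y]\lesssim Y[E]+Y[L^\perp]\lesssim Y[L^\perp],
\]
and $L'=L\cap y^\perp$ satisfies (1).

For (2), let $e_1,\dots,e_d$ be an orthonormal basis of $U$. By Step 1 there are $3$-planes $E^j$ as above and vectors $e_j'\in E^j$ with $e_j'\to e_j$. Let $L^\perp$ be the span of the $e_j'$. Then $\tr_LH\to0$. Since $E^1$ is thick, \eqref{thick} gives $Y[L^\perp]\lesssim\sum_jY[E^j]\lesssim Y[E^1]$. Now (2) follows from \eqref{EE}.
\end{proof}

The next lemma shows that the Ricci curvature in any direction, however small, is accounted for by planes which meet the strongly curved directions.

\begin{lemma}\label{rows}
Let $\gamma=1/100$ and $\eta=\gamma/(10n)$. If $b$ is small, then wherever $|\Rm|\ge b^{-3}$,
\[
H\le b^{-1/25}\big(S[L^\perp]+b^{3/2}s\,g\big)\qquad\text{for all $L$ with }\tr_LH\le\eta s .
\]
\end{lemma}

\begin{proof}
Let $\alpha=1/(100n)$ and $\theta_j=b^{2\alpha(j+1)}$, so that $\theta_j\ge b^{1/50}$ for $j<n$. Choose $s_0=C/b$ so that $s\ge s_0$ implies $|\Rm|\ge1/b$. For a unit vector $v$, put
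\[
\lambda=H(v,v),\qquad \psi=\lambda^{1+\gamma}s^{-\gamma}\le\lambda\le s .
\]
We prove by induction on $j$ that, on the set $\{s\ge s_0\}$,
\begin{equation}\label{uj}
u:=S[L^\perp](v,v)+b^{3/2}s+s_0-\theta_j\psi>0
\end{equation}
for all unit $v$ and all $L$ with $\dim L=j$ and $\tr_LH\le\eta s$. This is clear for $j=0$.

Let $j\ge1$ and suppose that \eqref{uj} fails. It holds where $s=s_0$, and $s<s_0$ at $t=0$. So there is a first time at which $u=0$ for some $x$, $L$ and $v$, and there $s>s_0$. At this point
\begin{equation}\label{touch}
S[L^\perp](v,v)\le\theta_j\lambda,\qquad \lambda\ge b^{3/2}s,\qquad b\lambda\le b^{1/2}\theta_j\psi ,
\end{equation}
where the last inequality follows from the second.

Suppose first that $\tr_LH=\eta s$. Take $L'$ from Lemma \ref{algebra}(1). By the induction hypothesis and \eqref{touch},
\[
\theta_{j-1}\psi\le b^{-\alpha}\big(S[L^\perp](v,v)+b\lambda+nb^2s\big)+b^{3/2}s+s_0\le Cb^{-\alpha}\theta_j\psi .
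\]
This is impossible, because $\theta_j=b^{2\alpha}\theta_{j-1}$.

So $\tr_LH<\eta s$. Extend $L$ and $v$ by radial parallel transport, and constantly in time. The constraint on $L$ holds nearby, so $\Box u\le0$ at our point.

Let $J(w,w)=S(v\wedge w)$, so that $\tr J=\lambda$. Since $J$ and $H$ are nonnegative,
\[
\langle J,H\rangle\le2\big(\tr_LJ\,\tr_LH+\tr_{L^\perp}J\,\tr_{L^\perp}H\big)\le2(\eta+\theta_j)\lambda s .
\]
Lemma \ref{evol}, $Q(S)\ge0$ and \eqref{touch} now give
\[
\Box\lambda\le\langle J,H\rangle+Cb^2s^2\le3\eta\lambda s,\qquad
\Box s\ge\frac{s^2}{2n},\qquad
\Box\,S[L^\perp](v,v)\ge-Cb\lambda s .
\]
The function $\psi$ is convex in $(\lambda,s)$. Hence
\[
\Box\psi\le\Big(3(1+\gamma)\eta-\frac{\gamma}{2n}\Big)s\psi\le-cs\psi .
\]
Thus $\Box u\ge(c\theta_j\psi-Cb\lambda)s>0$, a contradiction. This proves \eqref{uj}.

If $|\Rm|\ge b^{-3}$, then $s_0\le b^{3/2}s$. Either $\lambda\le b^{3/2}s$, or $\theta_j\psi\ge b^{7/200}\lambda$. In both cases the lemma follows.
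\end{proof}

\begin{lemma}\label{strict}
There is $b_0(n)>0$ such that, for $b\le b_0$, every $b$-pinched solution satisfies $S_b\ge b^7|\Rm|$ wherever $|\Rm|\ge b^{-3}$.
\end{lemma}

\begin{proof}
Scale so that $s=1$ at the given point. Lemma \ref{rows} and Lemma \ref{algebra}(2) give $H\wedge H\le b^{-1/10}(Y+b^{3/2}I)$. Absorbing the term $b\,H\wedge H$ of $Y$, we obtain
\begin{equation}\label{key}
H\wedge H\le2b^{-1/10}S+b^{4/3}I .
\end{equation}

Suppose that $S(\omega)\le Cb^7$ for a unit $2$-form $\omega$. Extend $\omega$ as before, and let $\phi=S(\omega)$. On a backward parabolic ball of definite size, $\phi$ is nonnegative and has bounded derivatives. By Taylor's formula, $\partial_t\phi\le Cb^{7/2}$ and $\Delta\phi\ge-Cb^{7/3}$ at the center. On the other hand, Lemma \ref{evol} and \eqref{key} give $\Box\phi\ge cb^2-Cb^{7/3}$. This is impossible for small $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
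We first show that a $b_0$-pinched solution satisfies \eqref{HI}. Suppose that $\Lambda_ig$ is $b_i$-pinched, starting from $\Lambda_0=1$. Since $|\partial_bS_b|\le C|\Rm|$, Lemma \ref{strict} shows that $\Lambda_{i+1}g$ is $b_{i+1}$-pinched, where
\[
b_{i+1}=b_i-cb_i^7,\qquad \Lambda_{i+1}=b_i^{-3}\Lambda_i .
\]
Then $b_i$ is comparable to $i^{-1/6}$, and $\log\Lambda_{i+1}\le Ci^{7/6}$ for $i\ge1$. Where $\Lambda_i<|\Rm|\le\Lambda_{i+1}$, we therefore have
\[
\Rm\ge-Cb_i\RR\ge-C\RR\,(\log|\Rm|)^{-1/7}.
\]
This gives \eqref{HI}.

Now let $g(t)$ be as in the theorem. There is $t_*<T$ such that $\NN_{x,t}(\tau)\ge\log0.79$ whenever $t-\tau\ge t_*$. Otherwise this inequality fails along a sequence with $t_i\to T$ and $\tau_i\to0$. By monotonicity in $\tau$, the conjugate heat kernels then subconverge to one based at the singular time whose Nash entropy is at most $\log0.79$ at all scales. Its tangent flows contradict the hypothesis.

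Where $|\Rm|$ is large enough, we have $\RR>0$ and $\Rm\ge-2\epsilon\RR$, so $S_{b_0}\ge(b_0^2-C\epsilon)\RR$. Take $\epsilon=b_0^2/C$. Then the solution on $[t_*,T)$ is $b_0$-pinched after a rescaling and a time shift.
\end{proof}

\section{\textbf{Singularity Models and Stability of Cylinders}}

A \emph{dilation limit} is a smooth pointed limit of the solutions $Q_ig(t_i+t/Q_i)$ based at $x_i$, where $Q_i=|\Rm|(x_i,t_i)\to\infty$. If the points are chosen as in \cite[Section 16]{H95}, then a complete limit with bounded curvature exists, by Perelman's noncollapsing theorem \cite{P}. We call it a \emph{singularity model}. A \emph{$\kappa$-solution} is a complete, nonflat, $\kappa$-noncollapsed ancient solution with bounded nonnegative curvature operator.

\begin{theorem}\label{models}
Under the hypotheses of Theorem \ref{main}, the following hold.
\begin{enumerate}
\item Every dilation limit has nonnegative curvature operator. Near the base point it is the product of a flat factor and a factor of dimension at least three with positive curvature operator.
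\item Every singularity model, of Type I or Type II, is a $\kappa$-solution.
\item Every tangent flow at time $T$ is smooth. It is $\R^n$, or $S^j\times\R^{n-j}$ with $j\ge3$.
\end{enumerate}
\end{theorem}

\begin{proof}
The proof of Theorem \ref{main} shows that, for every small $b$, a rescaling of the solution on $[t_*,T)$ is $b$-pinched. Given a blow-up sequence, let $b_i\to0$ slowly enough. Then (1) follows from \eqref{HI}, Theorem \ref{holonomy} and the strong maximum principle, and it implies (2). Lemma \ref{soliton} gives (3).
\end{proof}

Our last result has a hypothesis on the initial metric only.

\begin{theorem}\label{stable}
For every $n\ge3$ there is $\epsilon>0$ with the following property. Let $3\le k\le n$, and let $(M^n,g(0))$ be $(k,\epsilon)$-cylindrical. Then the Ricci flow becomes singular at a finite time $T$, and it satisfies \eqref{HI} and all the conclusions of Theorem \ref{models}. In particular, $|\Rm|\le C\RR$, and no singularity model is Ricci-flat.
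\end{theorem}

\begin{remark}
For $k\le n/2$, there is no closed convex $O(n)$-invariant cone which is preserved by the ODE $A'=Q(A)$, contains $S^k\times\R^{n-k}$ in its interior, and satisfies $|A|\le C\scal(A)$. Such a cone would contain the Einstein product $S^k\times S^k$, extended by zero to $\R^n$, in its interior. Increase the $2k$-dimensional Weyl part of this tensor slightly. Under the ODE, the scalar and Weyl parts evolve separately, and the Weyl part now blows up first.

The invariant cone $\RR\ge c(n)|\mathrm W|$ in high dimensions, announced by B\"ohm and Wilking (see \cite{Wi}), reaches exactly this threshold. Theorem \ref{stable} holds on both sides of it.
\end{remark}

\begin{proof}
\emph{Step 1: entropy.} We show that $\mu(g(0),\tau)>\log0.79$ for $\tau\in[\frac12,2]$, if $\epsilon$ is small. Let
\[
\mathcal W(u)=\int\tau\big(4|\nabla u|^2+\RR u^2\big)-u^2\log u^2-\big(n+\tfrac n2\log4\pi\tau\big)u^2 .
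\]
On the cylinder, $\mu(\cdot,\tau)\ge\log\Theta(S^k)$ for every $\tau>0$ \cite{LW}. So if $u$ is supported in one cylindrical chart and $\int u^2=m$, then
\[
\mathcal W(u)\ge\big(\log\Theta(S^k)-o(1)\big)m-m\log m\qquad\text{as }\epsilon\to0 .
\]
Cover $M$ by balls of radius $1/(100\epsilon)$ with bounded overlap. This gives functions $\phi_i$, each supported in one chart, with $\sum\phi_i^2=1$ and $\sum|\nabla\phi_i|^2=o(1)$. If $\int u^2=1$ and $m_i=\int\phi_i^2u^2$, then
\[
\mathcal W(u)=\sum_i\mathcal W(\phi_iu)+\sum_i\int u^2\phi_i^2\log\phi_i^2-o(1).
\]
By Jensen's inequality, the second sum is at least $\sum m_i\log m_i$. Hence $\mathcal W(u)\ge\log\Theta(S^k)-o(1)$, and Lemma \ref{density} gives the claim.

\smallskip
\emph{Step 2: the initial period.} The model cylinder becomes extinct at time $1$, and it satisfies $S_{b_0}\ge b_0^2\RR$. Fix $t_1\in(\frac12,1)$. If $\epsilon$ is small, the flow exists on $[0,t_1]$, and its curvature is everywhere as close as we like to that of the model. This follows from the doubling time estimate, compactness, and the uniqueness theorem of B.-L. Chen and X.-P. Zhu \cite{CZ}. In particular $S_{b_0}>0$ on $[0,t_1]$, and $|\Rm|\le\Lambda=\Lambda(n)$ at time $\frac12$.

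We choose $t_1=t_1(n)$ so close to $1$ that $\min\RR(\cdot,t_1)$ is very large. Since $\min\RR$ is nondecreasing and $\Box\RR\ge\RR^2/n$, we can arrange that $T<2$ and $|\Rm|\ge\Lambda b_0^{-3}$ on $M\times[t_1,T)$.

\smallskip
\emph{Step 3: up to the singular time.} For $t\in[\frac12,T)$, Perelman's monotonicity and Step 1 give
\[
\NN_{x,t}(\tau)\ge\mu(g(t-\tau),\tau)\ge\mu(g(0),t)>\log0.79 .
\]
Suppose that $S_{b_0}$ first acquires a null vector at a time $t_0\in(t_1,T)$. Then the solution on $[\frac12,t_0]$, rescaled by $\Lambda$, is $b_0$-pinched. By Step 2 and Lemma \ref{strict}, $S_{b_0}>0$ at time $t_0$, a contradiction.

Hence $S_{b_0}>0$ on $M\times[0,T)$, so $|\Rm|\le C\RR$, and the rescaled solution on $[\frac12,T)$ is $b_0$-pinched. This is all that was needed to derive \eqref{HI} and the conclusions of Theorem \ref{models}.
\end{proof}

\begin{remark}
The hypothesis $k\ge3$ enters through the density bound and through the copy of $\so(3)$ in Lemma \ref{algebra}. Near $S^2\times\R^{n-2}$, K\"ahler curvature tensors can satisfy $Y^\#\le CsY$ without dominating $H\wedge H/s$. We do not know whether Theorem \ref{stable} holds for $k=2$ and $n\ge4$.
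\end{remark}

\end{document}
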